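\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Roll waves on falling films]{Periodic roll waves on falling films at every supercritical Reynolds number}
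\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional free boundary Navier--Stokes equations on a plane of inclination $\theta\in(0,\pi/2]$ have periodic traveling wave solutions whenever the Reynolds number exceeds the instability threshold $\frac54\cot\theta$. The surface tension is arbitrary and may vanish, and no hypothesis on the Orr--Sommerfeld spectrum is made. The waves form a continuum which bifurcates from the laminar flow. Along it, the wavelength or the velocity gradient is unbounded, or the flow approaches stagnation at the free surface.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

Roll waves are the periodic wave trains that appear on a layer of viscous liquid running down an inclined plane. We take the liquid to be Newtonian and incompressible and the flow to be two-dimensional. The plane makes an angle $\theta\in(0,\pi/2]$ with the horizontal, and the $x$-axis points downstream. Lengths are measured in units of the mean thickness $d$ of the layer, and velocities in units of $U_0:=gd^2\sin\theta/(2\nu)$, where $g$ is the acceleration of gravity and $\nu$ the kinematic viscosity. The velocity $u=(u_1,u_2)$ and the pressure $P$ then obey
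\begin{subequations}\label{NS}
\begin{equation}
\left.
\begin{aligned}
R(u_t+u\cdot\nabla u)&=\dv T(u,P)+(2,-\gamma),\\
\dv u&=0,
\end{aligned}
\right\}\qquad 0<y<1+\eta(t,x).
\end{equation}
Here $T(u,P):=-PI+\nabla u+\nabla u^\top$ is the stress tensor, $R:=U_0d/\nu$ is the Reynolds number, and $\gamma:=2\cot\theta\geq0$. The boundary conditions are
\begin{equation}
\left.
\begin{aligned}
T(u,P)n&=\sigma\kappa n&&\text{on $y=1+\eta$,}\\
u_2&=\eta_t+u_1\eta_x&&\text{on $y=1+\eta$,}\\
u&=0&&\text{on $y=0$,}
\end{aligned}
\right\}
\end{equation}
\end{subequations}
where $\sigma\geq0$ is the dimensionless surface tension and
\[
J:=(1+\eta_x^2)^{1/2},\qquad n:=(-\eta_x,1)/J,\qquad \kappa:=\eta_{xx}/J^3.
\]

We seek solutions which depend on $(x-ct,y)$ only and have period $\lambda>0$ in the first variable. Let $\Omega_\eta:=\{0<y<1+\eta(x)\}$, $\Gamma_\eta:=\{y=1+\eta(x)\}$, and $p:=P+\gamma(y-1)$. Then \eqref{NS} becomes
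\begin{subequations}\label{P}
\begin{equation}\label{P1}
\left.
\begin{aligned}
R(u-ce_1)\cdot\nabla u&=\dv T(u,p)+2e_1&&\text{in $\Omega_\eta$,}\\
\dv u&=0&&\text{in $\Omega_\eta$,}\\
T(u,p)n&=(\sigma\kappa-\gamma\eta)n&&\text{on $\Gamma_\eta$,}\\
u_2&=(u_1-c)\eta'&&\text{on $\Gamma_\eta$,}\\
u&=0&&\text{on $y=0$,}\\
\textstyle\int_0^\lambda\eta\dd x&=0.
\end{aligned}
\right\}
\end{equation}
We ask in addition that the wave be faster than the particles on its surface:
\begin{equation}\label{P2}
u_1<c\quad\text{on $\Gamma_\eta$.}
\end{equation}
\end{subequations}
We fix $\beta\in(0,1)$ and consider $\lambda$-periodic solutions with $\eta>-1$ and
\[
u\in{\rm C}^{2+\beta}(\ov{\Omega_\eta}),\qquad p\in{\rm C}^{1+\beta}(\ov{\Omega_\eta}),\qquad\eta\in{\rm C}^{3+\beta}(\R).
\]
The only laminar (that is, $x$-independent) solution is the Nusselt flow
\[
(u,p,\eta)=(Ue_1,0,0),\qquad U(y):=2y-y^2,
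\]
which solves \eqref{P} for all $\lambda>0$ and $c>1$. Benjamin \cite{Be57} and Yih \cite{Yi63} showed that it is linearly unstable to long waves when
\begin{equation}\label{COND}
R>R_c:=\tfrac54\cot\theta.
\end{equation}
The waves that then develop have been studied in experiments and computations since the work of the Kapitzas \cite{KK49}, see \cite{KRSV12}. The question addressed here is whether \eqref{P} has nonlaminar solutions throughout the range \eqref{COND}.

Most existence results for viscous traveling surface waves require an applied force or stress that moves with the wave, see \cite{LT23,KT22,BN26}. With gravity as the only force, Stevenson \cite{St24} constructed roll waves for a viscous shallow water system, and Stevenson and Tice \cite{ST25} constructed bores for the Navier--Stokes equations in shallow layers with Navier slip.

The bifurcation of periodic waves from the Nusselt flow was studied by Pukhnachev \cite{Pu75} and by Nishida, Teramoto, and Yoshihara \cite{NTY05}. The latter authors examined the relevant eigenvalue problem with computer assistance \cite{NTY94}. The closest result to ours is due to Abraham and Wheeler \cite{AW26}. Under hypotheses on the Orr--Sommerfeld equation, they construct a local branch of roll waves and extend it by analytic global bifurcation theory. They verify these hypotheses in two regimes, namely small wavenumber and low Reynolds number. Outside such regimes the Orr--Sommerfeld problem, which is not self-adjoint, cannot be solved perturbatively. To our knowledge, the existence of roll waves under the sole assumption \eqref{COND} has remained open.

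We prove it here. Two ideas are taken from the work of Matioc and P\u ar\u au \cite{MP24} on hydroelastic waves. First, the wavelength serves as a bifurcation parameter, so that all physical constants stay fixed. Second, the boundary conditions are rearranged so that the profile is recovered by integration, which produces a compact nonlocal operator. In \cite{MP24} the dynamic condition is integrated. That would gain nothing in \eqref{P}, since the viscous normal stress has the same order as the curvature. Instead, we use the kinematic condition to eliminate the curvature and then integrate the kinematic condition itself. This turns \eqref{P} into a fixed point equation for a compact map, to which an equivariant degree applies.

No simplicity, nonresonance, or transversality condition is then needed. It suffices to show that the dispersion function has nonzero winding number on the region $c>1$. The main step is an identity for the Orr--Sommerfeld equation, see Lemma~\ref{L:key}, which shows at every Reynolds number that no neutral mode travels at the surface speed $c=1$.

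\begin{thm}\label{MT}
Let $\theta\in(0,\pi/2]$, $\sigma\geq0$, and $R>\frac54\cot\theta$. Then there exist $\lambda_*>0$, $c_*>1$, and a connected set $\cC$ of solutions $(\lambda,c,u,p,\eta)$ to \eqref{P} with the following properties.
\begin{itemize}
\item[(i)] The set $\cC$ contains the point $(\lambda_*,c_*,Ue_1,0,0)$ and is not reduced to it. All other elements of $\cC$ near this point have a nonconstant profile $\eta$ and satisfy $u_1<c$ in $\ov{\Omega_\eta}$.
\item[(ii)] There is a sequence of nonlaminar solutions in $\cC$ along which at least one of the following occurs:
\begin{itemize}
\item[(a)] $\lambda\to\infty$;
\item[(b)] $\max_{\ov{\Omega_\eta}}|\nabla u|\to\infty$;
\item[(c)] $\min_{\Gamma_\eta}(c-u_1)\to0$.
\end{itemize}
\end{itemize}
\end{thm}

\begin{rem}\label{R:1}\leavevmode
\begin{itemize}
\item[(i)] The topology is that of $\R^2\times\X$, see Section~\ref{Sec:22}. The pair $(2\pi/\lambda_*,c_*)$ is one of the finitely many zeros of the dispersion function \eqref{defM}, and $c_*$ is bounded by an absolute constant.
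\item[(ii)] Global bifurcation theorems usually allow for a compact branch, for instance a closed loop. There is no such alternative in Theorem~\ref{MT}.
\item[(iii)] We do not decide which of (a)--(c) occurs, and we do not claim that the period $\lambda$ is always minimal. Nothing is asserted for $R\leq R_c$, where other instabilities can occur on nearly horizontal planes \cite{FDK87}.
\end{itemize}
\end{rem}

\noindent Outline: Section~\ref{Sec:2} transforms \eqref{P} into the fixed point equation \eqref{FP}. Section~\ref{Sec:3} locates the neutral modes of the Nusselt flow and computes their total index. Section~\ref{Sec:4} contains the a priori bounds, the degree argument, and the proof of Theorem~\ref{MT}. Condition \eqref{COND} is assumed throughout; in particular $R>0$.

\section{Equivalent formulations of the roll wave problem}\label{Sec:2}

\subsection{The formulation without curvature}\label{Sec:21}
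Let $\p_\tau:=J^{-1}{\rm d}/{\rm d}x$ be the arclength derivative on $\Gamma_\eta$, and let $\tau:=(1,\eta')/J$. Differentiating the kinematic condition \eqref{P1}$_4$ along $\Gamma_\eta$ gives
\begin{equation}\label{curv}
J(c-u_1)\kappa=-\p_\tau u\cdot n.
\end{equation}
Hence, if \eqref{P1}$_4$ and \eqref{P2} hold, the dynamic condition \eqref{P1}$_3$ is equivalent to
\begin{equation}\label{dyn}
T(u,p)n+a(\p_\tau u\cdot n)n=-\gamma\eta n,\qquad a:=\frac{\sigma}{J(c-u_1)}.
\end{equation}
Second derivatives of $\eta$ no longer appear in \eqref{dyn}.

We also record the equations for the perturbation $w:=u-Ue_1$, where the polynomial $U$ is evaluated on all of $\Omega_\eta$. Since $U(1+\eta)=1-\eta^2$ and $U'(1+\eta)=-2\eta$, they read
\begin{equation}\label{pert}
\left.
\begin{aligned}
R\big[(u-ce_1)\cdot\nabla w+w_2U'e_1\big]&=\dv T(w,p)&&\text{in $\Omega_\eta$,}\\
\dv w&=0&&\text{in $\Omega_\eta$,}\\
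T(w,p)n&=(\sigma\kappa-\gamma\eta)n+2\eta(n_2,n_1)&&\text{on $\Gamma_\eta$,}\\
w_2-\eta'w_1&=(1-c-\eta^2)\eta'&&\text{on $\Gamma_\eta$,}\\
w&=0&&\text{on $y=0$.}
\end{aligned}
\right\}
\end{equation}

\subsection{The fixed point formulation}\label{Sec:22}
Let $\Omega:=\R\times(0,1)$. Through the change of variables
\[
(x,y)=\big(\lambda q,(1+\eta)z\big),\qquad(q,z)\in\Omega,
\]
we identify $\lambda$-periodic functions on $\Omega_\eta$ with $1$-periodic functions on $\Omega$, and we regard $\eta$ as a $1$-periodic function of $q$. Derivatives always refer to the physical variables $(x,y)$. Let
\[
\X\subset{\rm C}^2(\ov\Omega)^2\times{\rm C}^3(\R)\qquad\text{and}\qquad\Y\subset{\rm C}^{1+\beta}(\ov\Omega)^2\times{\rm C}^{2+\beta}(\R)
\]
be the Banach spaces of $1$-periodic pairs $\zeta=(w,\eta)$ for which $\eta$ has mean zero. The embedding $\X\subset\Y$ is compact. Translations in $q$ define a strongly continuous isometric action of $S^1$ on $\X$. We write $\mu:=(\lambda,c)$ and $u:=Ue_1+w$, and we set
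\[
\cV:=\{(\mu,\zeta)\in(0,\infty)\times\R\times\Y\,:\,\text{$\eta>-1$, and $u_1<c$ on $\Gamma_\eta$}\}.
\]
For $(\mu,\zeta)\in\cV$, the coefficient $a$ in \eqref{dyn} is of class ${\rm C}^{1+\beta}$, and we put
\[
\Lambda:=\|\p_\tau a\|_\infty+\|a\kappa\|_\infty.
\]

\begin{lemma}\label{L:Stokes}
Given $(\mu,\zeta)\in\cV$, the operator
\[
A(\mu,\zeta)[v,p]:=\Big(-\dv T(v,p),\ \dv v,\ \big(T(v,p)n+a(\p_\tau v\cdot n)n+\Lambda v\big)\big|_{\Gamma_\eta}\Big)
\]
is an isomorphism from the space of periodic pairs $(v,p)\in{\rm C}^{2+\beta}\times{\rm C}^{1+\beta}$ with $v=0$ on $y=0$ onto the space of periodic triples in ${\rm C}^\beta\times{\rm C}^{1+\beta}\times{\rm C}^{1+\beta}$. It is locally Lipschitz continuous in $(\mu,\zeta)$ with respect to the operator norm.
\end{lemma}
\begin{proof}
Let $A(\mu,\zeta)[v,p]=0$, and set $v_n:=v\cdot n$ and $v_\tau:=v\cdot\tau$. Since $\p_\tau v\cdot n=\p_\tau v_n+\kappa v_\tau$, integration by parts over one period gives
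\[
\frac12\int_{\Omega_\eta}|\nabla v+\nabla v^\top|^2+\int_{\Gamma_\eta}\Big(\Lambda|v|^2-\frac12(\p_\tau a)v_n^2+a\kappa v_\tau v_n\Big)=0.
\]
The boundary integrand is nonnegative. Hence $v=0$, and then $p=0$.

The Stokes system is elliptic in the sense of Agmon, Douglis, and Nirenberg, and the no-slip condition is complementing. To check the condition on $\Gamma_\eta$, freeze $a$, drop $\Lambda$, and repeat the above computation in a half-plane for a decaying solution with tangential frequency $\xi\neq0$. The boundary term is $ia\xi|v_n|^2$, which is purely imaginary, so the solution vanishes. Thus the Schauder estimate \cite[Theorem~9.3]{ADN64} holds, and by injectivity its lower order terms can be omitted.

All of this remains valid when we shrink first $(a,\Lambda)$ and then $\eta$ linearly to zero. At the end of this deformation we have the classical Stokes problem in a flat strip, with a no-slip condition on one side and a traction condition on the other. That problem is solvable by Korn's inequality, the Lax--Milgram lemma, and elliptic regularity. The method of continuity now gives surjectivity. The last claim follows from the form of the coefficients in the variables $(q,z)$.
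\end{proof}

For $(\mu,\zeta)\in\cV$ we define $(u^+,p^+)$ by
\begin{equation}\label{uplus}
A(\mu,\zeta)[u^+,p^+]=\big(2e_1-R(u-ce_1)\cdot\nabla u,\ 0,\ \Lambda u-\gamma\eta n\big).
\end{equation}
Let $\cV'$ be the open subset of $\cV$ on which $u_1^+<c$ on $\Gamma_\eta$. For $(\mu,\zeta)\in\cV'$, let $\eta^+$ be the periodic function with mean zero such that
\begin{equation}\label{etaplus}
(\eta^+)'=\frac{u_2^+}{u_1^+-c}\Big|_{\Gamma_\eta}-\delta,
\end{equation}
where the constant $\delta$ is the mean of the first term on the right. Finally, we set
\[
K(\mu,\zeta):=(u^+-Ue_1,\eta^+),\qquad\cO:=\cV'\cap(\R^2\times\X).
\]

\begin{prop}[Equivalence of the formulations]\label{P:eq}
The map $K:\cO\to\X$ is continuous and $S^1$-equivariant, and each point of $\cO$ has a neighborhood with relatively compact image. The solutions to \eqref{P} correspond one-to-one to the solutions $(\mu,\zeta)\in\cO$ of
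\begin{equation}\label{FP}
\zeta=K(\mu,\zeta).
\end{equation}
\end{prop}
\begin{proof}
By Lemma~\ref{L:Stokes}, $K$ is continuous from $\cV'$ into ${\rm C}^{2+\beta}\times{\rm C}^{3+\beta}$. Since $\X\subset\Y$ is compact, the first statement follows.

A solution to \eqref{P} satisfies \eqref{dyn}, so $u^+=u$ and $\eta^+=\eta$. Conversely, let \eqref{FP} hold. Since $\dv u=0$ and $u=0$ on $y=0$, the flux of $u$ through one period of $\Gamma_\eta$ vanishes. Hence, by \eqref{etaplus},
\[
0=\int_0^\lambda\big(u_2-(u_1-c)\eta'\big)\dd x=\delta\int_0^\lambda(u_1-c)\dd x,
\]
and so $\delta=0$. This is the kinematic condition. The terms containing $\Lambda$ cancel in \eqref{uplus}, so \eqref{dyn} holds with $p=p^+$. Therefore $(u,p,\eta)$ solves \eqref{P}.
\end{proof}

\section{Neutral modes of the Nusselt flow}\label{Sec:3}

\subsection{The dispersion function}\label{Sec:31}
We linearize \eqref{pert} at the Nusselt flow and insert the velocity $(\p_y,-\p_x)(\phi e^{ikx})$ and the profile $\hat\eta e^{ikx}$. We regard $\phi$ as a function of the depth $s:=1-y$, primes denote derivatives in $s$, and
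\[
b:=c-1,\qquad V(s):=c-U=s^2+b,\qquad\omega:=\phi''-k^2\phi.
\]
After eliminating the pressure we obtain the Orr--Sommerfeld problem
\begin{subequations}\label{OS}
\begin{equation}\label{OS1}
\left.
\begin{gathered}
\omega''-k^2\omega+ikR(V\omega-2\phi)=0\quad\text{in $(0,1)$},\\
\phi(1)=\phi'(1)=0,\qquad\phi(0)=b\hat\eta,\qquad\phi''(0)+k^2\phi(0)=2\hat\eta,
\end{gathered}
\right\}
\end{equation}
together with the normal stress condition
\begin{equation}\label{OS2}
G[\phi]:=-\phi'''(0)+(3k^2-ikRb)\phi'(0)=ik(\gamma+\sigma k^2)\hat\eta.
\end{equation}
\end{subequations}
We use these equations also for $k=0$ and for complex $c$. In this section, integrals without limits are over $(0,1)$.

Let $H:=\{\psi\in H^2((0,1),\C)\,:\,\psi(1)=\psi'(1)=0\}$ and
\begin{align*}
\cD(\phi,\psi)&:=\int\big[(\phi''+k^2\phi)(\ov\psi''+k^2\ov\psi)+4k^2\phi'\ov\psi'\big],\\
\cB(\phi,\psi)&:=\int\big[(V\phi'-2s\phi)\ov\psi'+k^2V\phi\ov\psi\big].
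\end{align*}
We have $(\p_s^2-k^2)^2=(\p_s^2+k^2)^2-4k^2\p_s^2$ and $V\phi''-2\phi=(V\phi'-2s\phi)'$. Integration by parts therefore shows that every solution to \eqref{OS1} satisfies
\begin{equation}\label{W}
G[\phi]\ov\psi(0)+2\hat\eta\,\ov\psi'(0)+\cD(\phi,\psi)=ikR\,\cB(\phi,\psi)\qquad\text{for all $\psi\in H$.}
\end{equation}
For real $c$ and $\phi\in H$ we note that
\begin{equation}\label{ReB}
\re\cB(\phi,\phi)=\int\big[V(|\phi'|^2+k^2|\phi|^2)+|\phi|^2\big].
\end{equation}

Set $\|\phi\|_k^2:=\int(|\phi''|^2+k^2|\phi'|^2+k^4|\phi|^2)$. There is an absolute constant $C$ such that
\begin{equation}\label{Korn}
\|\phi\|_{H^2}\leq C\|\phi\|_k,\qquad C^{-1}\|\phi\|_k^2\leq\cD(\phi,\phi)\leq C\|\phi\|_k^2
\end{equation}
for $\phi\in H$ and $k\geq0$. Only the lower bound on $\cD$ for $k>0$, which is Korn's inequality, needs comment. Extend $\phi$ by zero to $(0,\infty)$ and rescale to $k=1$. With $f:=\phi''+\phi$, the $L^2$-norms satisfy $\|\phi''\|\leq\|f\|+\|\phi\|$ and
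\[
\|\phi\|^2\leq\|\phi\|\|f\|+\|\phi'\|^2+|\phi(0)\phi'(0)|,\qquad|\phi(0)\phi'(0)|\leq2\|\phi'\|(\|\phi\|\|\phi''\|)^{1/2}.
\]
The bound follows from Young's inequality.

\begin{lemma}\label{L:M}
For $k\geq0$ and $c\geq1$, problem \eqref{OS1} with $\hat\eta=1$ has a unique solution $\phi$. The functions
\begin{equation}\label{defM}
G(k,c):=G[\phi]\qquad\text{and}\qquad M(k,c):=G(k,c)-ik(\gamma+\sigma k^2)
\end{equation}
are real-analytic, and \eqref{OS} has a nontrivial solution iff $M(k,c)=0$. Moreover,
\begin{equation}\label{long}
M(k,c)=3(2-c)+ik\,r(c)+O(k^2)\qquad\text{as $k\to0$,}
\end{equation}
where $r$ is real-valued and $r(2)=\frac85(R-R_c)>0$.
\end{lemma}
\begin{proof}
Let $\phi$ solve \eqref{OS1} with $\hat\eta=0$, and take $\psi=\phi$ in \eqref{W}. For $k>0$ the imaginary part and \eqref{ReB} give $\phi=0$; this is the classical argument of Synge and Joseph, cf. \cite{Jo68}. For $k=0$ the real part gives $\phi=0$. The first claims follow.

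Now take $\psi_0:=1-\frac32s+\frac12s^3$ in \eqref{W}. Since $\int\phi''\psi_0''=3\phi(0)=3b$, we obtain
\[
G(k,c)=3-3b+ikR\int(V\phi_0'-2s\phi_0)\psi_0'+O(k^2),
\]
where $\phi_0$ is the solution for $k=0$, which is real. For $c=2$ we have $\phi_0=(1-s)^2$, and the integral equals $3\int(1-s^2)^2=\frac85$. As $\gamma=\frac85R_c$, this proves \eqref{long}.
\end{proof}

The expansion \eqref{long} is the long wave instability of \cite{Be57,Yi63}.

\subsection{Location and index of the neutral modes}\label{Sec:32}
We will show that $G$ avoids the ray $i[0,\infty)$ on three sides of a large rectangle. The side $c=1$ is the delicate one. Testing with $\omega$ leaves a term at the wall which has no sign, and the multiplier $\chi$ below is designed to remove it.

\begin{lemma}\label{L:key}
We have $\im G(k,1)<0$ for all $k>0$.
\end{lemma}
\begin{proof}
For $c=1$ we have $V=s^2$, $\phi(0)=0$, $\omega(0)=2$, and
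\[
G(k,1)=-\omega'(0)+2k^2\phi'(0).
\]
By \eqref{W} with $\psi=\phi$ and \eqref{ReB}, we have $-2\im\phi'(0)=kR\re\cB(\phi,\phi)>0$. It thus suffices to prove that $\im\omega'(0)\geq0$.

Since $\phi(0)=\phi(1)=\phi'(1)=0$, we have
\begin{equation}\label{ibp}
\int\ov\phi\omega=-\int(|\phi'|^2+k^2|\phi|^2),\qquad2\re\int s\ov\phi'\omega=-\int(|\phi'|^2-k^2|\phi|^2).
\end{equation}
Define
\[
\chi:=(1-s^2)\omega+2s\phi'-2\phi.
\]
Then $\chi(0)=2$, $\chi(1)=0$, and $\chi'=(1-s^2)\omega'+2k^2s\phi$. Integrating by parts and using $\int2s\ov\phi\omega'=-\int(2\ov\phi+2s\ov\phi')\omega$, we get
\[
\int\ov\chi(\omega''-k^2\omega)=-2\omega'(0)-\int(1-s^2)(|\omega'|^2+k^2|\omega|^2)+4k^2\int\ov\phi\omega.
\]
By \eqref{ibp}, both integrals on the right are real. The differential equation in \eqref{OS1} therefore yields
\[
2\im\omega'(0)=kR\re\int\ov\chi(s^2\omega-2\phi).
\]
Expanding both sides, one checks the pointwise identity
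\[
\re\big[\ov\chi(s^2\omega-2\phi)\big]=(1-s^2)|s\omega-\phi'|^2+|s\phi'-2\phi|^2-|\phi'|^2+2\re\big[(s\ov\phi'-\ov\phi)\omega\big].
\]
By \eqref{ibp}, the integral of the last two terms is $3k^2\int|\phi|^2$. Hence
\[
2\im\omega'(0)=kR\int\Big[(1-s^2)|s\omega-\phi'|^2+|s\phi'-2\phi|^2+3k^2|\phi|^2\Big]\geq0.\qedhere
\]
\end{proof}

Next we treat fast waves and short waves.

\begin{lemma}\label{L:far}\leavevmode
\begin{itemize}
\item[(i)] There is an absolute constant $c_0>2$ such that $\re G(k,c)<0$ for all $k>0$ and $c\geq c_0$.
\item[(ii)] There is $k_1>0$ such that $G(k,c)\notin i[0,\infty)$ for all $k\geq k_1$ and $c\geq1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $b\geq1$. We test with the displacement $\psi:=\phi/V$, as in \cite{Ho61}. Then $\psi(0)=1$, $\psi'(0)=\phi'(0)/b$, and $\cB(\phi,\psi)=\int V^2(|\psi'|^2+k^2|\psi|^2)$ is real. Since $b\psi-\phi=-s^2\phi/V$, we also have $\|b\psi-\phi\|_k\leq Cb^{-1}\|\phi\|_k$. The real part of \eqref{W} and \eqref{Korn} give
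\[
b\re G=-\re\cD(\phi,b\psi)-2\re\phi'(0)\leq-C^{-1}\|\phi\|_k^2+Cb^{-1}\|\phi\|_k^2+C\|\phi\|_k.
\]
As $b=\phi(0)\leq C\|\phi\|_k$, the right-hand side is negative for large $b$.

(ii) Suppose that $G(k,c)\in i[0,\infty)$ along a sequence with $k\to\infty$ and $c\geq1$. We have $|\im\cB(\phi,\phi)|\leq2k^{-3}\|\phi\|_k^2$. Hence the real part of \eqref{W} with $\psi=\phi$ shows that $\|\phi\|_k^2\leq C|\phi'(0)|$ for large $k$. Let $\Phi(t):=k^2\phi(t/k)$, extended by zero for $t>k$. Then $\|\Phi\|_{H^2}^2\leq C|\Phi'(0)|$. So $\Phi$ is bounded in $H^2(0,\infty)$, and $B:=k^2b=\Phi(0)$ is bounded.

For $\Psi\in H^2(0,\infty)$ real and supported in $[0,k]$, the identity \eqref{W} becomes
\begin{equation}\label{Wsc}
k^{-1}G\,\Psi(0)+2\Psi'(0)+\int_0^\infty\big[(\Phi''+\Phi)(\Psi''+\Psi)+4\Phi'\Psi'\big]\dd t=iRk^{-3}I(\Psi),
\end{equation}
where
\[
I(\Psi):=\int_0^\infty\big[\big((t^2+B)\Phi'-2t\Phi\big)\Psi'+(t^2+B)\Phi\Psi\big]\dd t.
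\]
For $\Psi_0:=(1+t)e^{-t}$ we have $\Psi_0'(0)=0$, and integration by parts shows that the integral on the left of \eqref{Wsc} equals $2\Phi(0)$. Cutting $\Psi_0$ off in $[k/2,k]$, we thus obtain
\begin{equation}\label{short}
k^{-1}G+2B=iRk^{-3}I(\Psi_0)+O(e^{-k/4}).
\end{equation}
The real part of \eqref{short} gives $B\to0$. By \eqref{Wsc} with $\Psi(0)=0$, any weak limit $\Phi_\infty\in H^2(0,\infty)$ of $\Phi$ solves $(\p_t^2-1)^2\Phi_\infty=0$ with $\Phi_\infty(0)=0$ and $\Phi_\infty''(0)=2$. Therefore $\Phi_\infty=-te^{-t}$ and
\[
I(\Psi_0)\to-2\int_0^\infty t^3(1+t)e^{-2t}\dd t=-\frac94.
\]
The imaginary part of \eqref{short} now gives $\im G<0$ for large $k$, a contradiction.
\end{proof}

The following lemma rules out curves of neutral modes.

\begin{lemma}\label{L:iso}
The zeros of $M$ in $(0,\infty)\times[1,\infty)$ are isolated.
\end{lemma}
\begin{proof}
The solutions of the differential equation in \eqref{OS1} with $\phi(1)=\phi'(1)=0$ are parametrized by $\phi''(1)$ and $\phi'''(1)$. The three conditions at $s=0$ form a linear system for these two numbers and $\hat\eta$. Its determinant $\Delta(k,c)$ is an entire function on $\C^2$. Wherever \eqref{OS1} is uniquely solvable, $\Delta$ is a nonvanishing multiple of $M$. In particular, $\Delta(0,c)$ is a nonzero constant times $2-c$.

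We first show that the zeros of $\Delta(k,\cdot)$ with $\im c\geq0$ are bounded, uniformly for $k>0$ in bounded sets. Let $(\phi,\hat\eta)$ solve \eqref{OS} with $\im b\geq0$ and $b\neq0$, and set $D:=\cD(\phi,\phi)$ and $E:=\int(|\phi'|^2+k^2|\phi|^2)$. We take $\psi=\phi$ in \eqref{W} and use \eqref{OS2}, \eqref{Korn}, and $\hat\eta=\phi(0)/b$. This gives
\[
\big(D^2+(kR|b|E)^2\big)^{1/2}\leq|D-ikRbE|\leq C|b|^{-1}D+CkRE,
\]
where the first inequality holds because $\im b\geq0$. For large $|b|$ it follows that $\phi=0$ and $\hat\eta=0$.

Let $Q$ be the set of $k>0$ for which $\Delta(k,c)=\Delta(k,\ov c)=0$ for some $c\in\C$. Such $c$ obey the bound just proved. For small $k>0$, Rouch\'e's theorem shows that $\Delta(k,\cdot)$ has exactly one zero in a fixed large disc. By \eqref{long}, this zero is $2+\frac{8}{15}ik(R-R_c)+O(k^2)$, which is not real. Hence small $k$ do not belong to $Q$.

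Near any given $k>0$, the zeros of $\Delta(k,c)$ and of $\ov{\Delta(\ov k,\ov c)}$ in a suitable large disc are the roots of two monic polynomials in $c$ with coefficients analytic in $k$. Locally, $Q$ is the set of real zeros of their resultant. So $Q$ is locally either discrete or a whole interval. Since $(0,\infty)$ is connected, $Q$ is discrete. Every real zero $(k,c)$ of $M$ with $k>0$ has $k\in Q$, and $\Delta(k,\cdot)\not\equiv0$. The claim follows.
\end{proof}

\begin{prop}\label{P:index}
The function $M$ has finitely many zeros $(k_j^*,c_j^*)$, $1\leq j\leq N_0$, in $(0,\infty)\times[1,\infty)$. They satisfy $1<c_j^*<c_0$, and the sum of the winding numbers of $M$ around them is $\pm1$.
\end{prop}
\begin{proof}
If $M(k,c)\in i[0,\infty)$, then $G(k,c)\in i[0,\infty)$, because $\gamma+\sigma k^2\geq0$. By Lemmas~\ref{L:key} and~\ref{L:far}, this is impossible if $c=1$, if $c\geq c_0$, or if $k\geq k_1$.

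By \eqref{long}, there is $k_0\in(0,k_1)$ with the following property. For $0<k\leq k_0$, the function $\re M(k,\cdot)$ is strictly decreasing on $[1,c_0]$ and vanishes at a single point $c=2+O(k^2)$, at which $\im M>0$. So all zeros of $M$ lie in the interior of the rectangle $[k_0,k_1]\times[1,c_0]$. By Lemma~\ref{L:iso}, there are finitely many. The image under $M$ of the boundary of the rectangle meets the ray $i[0,\infty)$ exactly once, namely on the side $k=k_0$, and there it crosses the ray. Its winding number about $0$ is therefore $\pm1$.
\end{proof}

\section{Global bifurcation analysis}\label{Sec:4}
The trivial solutions of \eqref{FP} are the points $(\mu,0)$ with $\mu\in\Pi:=(0,\infty)\times(1,\infty)$. In Section~\ref{Sec:41} we attach indices to them, in Section~\ref{Sec:42} we prove a compactness result for the nontrivial solutions, and in Section~\ref{Sec:43} we combine the two.

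\subsection{Linearization at the Nusselt flow}\label{Sec:41}
We subtract the Nusselt flow in \eqref{uplus} and note that $\Lambda=O(\|\zeta\|)$. By Lemma~\ref{L:Stokes},
\begin{equation}\label{lin}
K(\mu,\zeta)=L(\mu)\zeta+O(\|\zeta\|_\X^2),\qquad\text{locally uniformly in $\mu\in\Pi$.}
\end{equation}
The operator $L(\mu)$ is compact and depends continuously on $\mu$. It is given by $L(\mu)\zeta=(w^+,\eta^+)$, where $\dv w^+=0$, $w^+=0$ on $y=0$, and
\begin{equation}\label{defL}
\left.
\begin{aligned}
\dv T(w^+,p^+)&=R\big[(U-c)\p_xw+w_2U'e_1\big]&&\text{in $0<y<1$,}\\
T(w^+,p^+)e_2+\frac{\sigma}{c-1}(\p_xw_2^+)e_2&=2\eta e_1-\gamma\eta e_2&&\text{on $y=1$,}\\
(1-c)(\eta^+)'&=w_2^+&&\text{on $y=1$.}
\end{aligned}
\right\}
\end{equation}
Let $\X_0$ consist of the $q$-independent elements of $\X$. For $m\geq1$, let $\X_m$ consist of the elements $\re(Ze^{2\pi imq})$ with $Z\in{\rm C}^2([0,1],\C^2)\times\C$. We view $\X_m$ as a complex space, on which $L(\mu)$ acts complex-linearly.

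A loop of invertible operators on $\X_m$ of the form identity plus compact has a winding number, namely that of the determinant of a close finite rank approximation. Let $d_m(\mu)$ be the winding number of $(I-L)|_{\X_m}$ along a small circle around $\mu$. It is well defined by the next lemma.

\begin{lemma}\label{L:lin}
The operator $I-L(\mu)$ is invertible on $\X_0$ for all $\mu\in\Pi$. It is invertible on $\X$ iff $\mu$ does not belong to the discrete set
\[
\Sigma:=\{(2\pi m/k_j^*,c_j^*)\,:\,m\geq1,\ 1\leq j\leq N_0\}.
\]
Every nonzero element of its kernel has $\eta\neq0$. Moreover, $d_m(\mu)$ is the winding number of $(\lambda,c)\mapsto M(2\pi m/\lambda,c)$ around $\mu$.
\end{lemma}
\begin{proof}
An element of the kernel that lies in $\X_0$ has $\eta=0$, $w_2=0$, $\p_y^2w_1=0$, and $w_1(0)=\p_yw_1(1)=0$. So it vanishes. On $\X_m$, the equation $\zeta=L(\mu)\zeta$ is equivalent to \eqref{OS} with $k=2\pi m/\lambda$. The statements on the kernel thus follow from Lemma~\ref{L:M} and Proposition~\ref{P:index}.

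For $\alpha\in\C$, let $S_\alpha$ be the operator $(I-L)|_{\X_m}$ with $\gamma$ replaced by $\gamma+\alpha$ in \eqref{defL}. It is invertible iff $M-ik\alpha\neq0$. Furthermore, $S_\alpha$ is affine in $\alpha$, and its linear part has rank one. On a small disc around a zero of $M$, the operator $S_1$ is invertible, so it has winding number zero. The function $\alpha\mapsto\det(S_1^{-1}S_\alpha)$ is affine, equals $1$ at $\alpha=1$, and vanishes where $M=ik\alpha$. Hence
\[
\det(S_1^{-1}S_0)=\frac{M}{M-ik},
\]
which proves the last claim.
\end{proof}

\subsection{A priori bounds}\label{Sec:42}
For $N\geq1$, let $\cS_N$ be the set of solutions to \eqref{FP} with $\zeta\neq0$ and
\[
\lambda\leq N,\qquad|\nabla u|\leq N\ \text{in $\Omega_\eta$},\qquad c-u_1\geq1/N\ \text{on $\Gamma_\eta$}.
\]

\begin{lemma}\label{L:comp}
The set $\cS_N$ is contained in a compact subset of $\cO$.
\end{lemma}
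\begin{proof}
Constants in this proof depend only on $N$ and the physical parameters.

\emph{Step 1: the profile.} Since $|u|\leq Ny$, the kinematic condition gives $|\eta'|\leq N^2(1+\eta)$. As $\eta$ vanishes somewhere, we have $|\log(1+\eta)|\leq N^3$. Hence $u$ and $\eta'$ are bounded and $c\geq-C$. By \eqref{curv},
\begin{equation}\label{eta2}
|\eta''|\leq C/\min_{\Gamma_\eta}(c-u_1).
\end{equation}

\emph{Step 2: $1/\lambda$ and $c$ are bounded.} Otherwise there is a sequence in $\cS_N$ along which $\lambda\to0$ or $c\to\infty$. In both cases
\[
\e:=\lambda/\min_{\Gamma_\eta}(c-u_1)\to0,
\]
and $\|\eta\|_\infty+\|\eta'\|_\infty\leq C\e$ by \eqref{eta2}. We take integrals and $L^2$-norms over $0<x<\ell$, where $\ell\in[1,N+1]$ is a multiple of $\lambda$. The domains converge in ${\rm C}^1$ to a flat strip, so the inequalities of Korn and Poincar\'e and the trace inequality hold with uniform constants. From $w_2=(u_1-c)\eta'$ on $\Gamma_\eta$ and $\|\eta\|\leq\lambda\|\eta'\|$, we get
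\begin{equation}\label{etaL2}
\|\eta'\|\leq C\|\nabla w\|,\qquad\|\eta\|\leq C\e\|\nabla w\|.
\end{equation}
In particular $\nabla w\neq0$, since $\zeta\neq0$.

We multiply \eqref{pert}$_1$ by $w$ and integrate. The transport term drops out, because $u-ce_1$ is tangent to the boundary. Since $\kappa\eta'$, $\eta\eta'$, and $\eta^3\eta'$ are derivatives of periodic functions, we obtain
\[
\frac12\int_{\Omega_\eta}|\nabla w+\nabla w^\top|^2+R\int_{\Omega_\eta}U'w_1w_2=\int_0^\ell\big[2\eta(w_1-\eta'w_2)-\sigma\kappa\eta^2\eta'\big]\dd x.
\]
By \eqref{etaL2}, the right-hand side is $O(\e\|\nabla w\|^2)$. Hence $\|\nabla w\|\leq C\|w_2\|$ for small $\e$. Along a subsequence, and after flattening, $w/\|\nabla w\|$ converges weakly in $H^1$ and strongly in $L^2$ to a periodic field $v$ on the strip $0<y<1$. This field satisfies
\begin{equation}\label{limv}
\dv v=0,\qquad v=0\ \text{on $y=0$},\qquad v_2\neq0.
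\end{equation}

We claim that $\p_xv=0$, which contradicts \eqref{limv}. If $\lambda\to0$, this is clear. If $c\to\infty$, we test \eqref{pert}$_1$ with $\xi:=(\p_y\varphi,-\p_x\varphi)$. Here $\varphi$ is a fixed smooth function of $(x/\ell,y)$, $1$-periodic in the first argument, with $\varphi=\p_y\varphi=0$ on $y=0$. The capillary term is
\[
\int_{\Gamma_\eta}\kappa n\cdot\xi=-\int_{\Gamma_\eta}(\tau-e_1)\cdot\p_\tau\xi=O(\|\eta'\|).
\]
Together with \eqref{etaL2} and the bound on $u$, this gives
\[
cR\int_{\Omega_\eta}\p_xw\cdot\xi=O(\|\nabla w\|).
\]
Thus $\int\p_xv\cdot\xi=0$ for all such $\xi$. We let $\varphi$ approximate, in $H^1$, the $x$-derivative of the stream function of $v$, and obtain $\p_xv=0$.

\emph{Step 3: regularity.} By Steps 1 and 2, $\mu$ stays in a compact subset of $(0,\infty)\times\R$, and $\eta'$ and $a$ are uniformly Lipschitz. By \eqref{P1}$_1$, $\nabla p$ is bounded in $W^{-1,r}$ for every $r\in(1,\infty)$. Testing the same equation with $ye_2$ bounds the mean of $p$. Hence $p$ is bounded in $L^r$, by the inequality of Ne\v cas.

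The pair $(u,p)$ solves the Stokes system with a bounded right-hand side and with the boundary condition \eqref{dyn}. This condition is complementing, uniformly in our range of coefficients, by the proof of Lemma~\ref{L:Stokes}. The $L^r$-estimate \cite[Theorem~10.5]{ADN64} therefore bounds $u$ in $W^{2,r}$, and hence in ${\rm C}^{1+\beta'}$ for some $\beta'>\beta$. The kinematic condition then bounds $\eta$ in ${\rm C}^{2+\beta'}$.

Consequently, each sequence in $\cS_N$ has a subsequence converging in $\R^2\times\Y$ to a point of $\cV$. By Lemma~\ref{L:Stokes}, $u=u^+$ converges in ${\rm C}^{2+\beta}$, and the limit point lies in $\cV'$. By \eqref{FP}, the subsequence converges in $\R^2\times\X$ to a point of $\cO$.
\end{proof}

\subsection{Bifurcation analysis for \eqref{FP}}\label{Sec:43}
Let
\[
\cS:=\{(\mu,\zeta)\in\cO\,:\,\zeta=K(\mu,\zeta),\ \zeta\neq0\}\cup(\Sigma\times\{0\}).
\]
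By Proposition~\ref{P:eq}, \eqref{lin}, and Lemma~\ref{L:lin}, this set is closed in $\cO$ and locally compact. It contains no point with $0\neq\zeta\in\X_0$, since the Nusselt flow is the only laminar solution.

The next lemma is an instance of the global Hopf bifurcation theorem \cite{AY78,CMY78,GM93,IV03}. We recall its proof in our setting.

\begin{lemma}\label{L:Hopf}
If $\cC$ is a compact connected component of $\cS$, then
\[
D_m:=\sum_{(\mu,0)\in\cC}d_m(\mu)=0\qquad\text{for every $m\geq1$.}
\]
\end{lemma}
\begin{proof}
Since $\cS$ is locally compact and $\Sigma$ is discrete, $\cC$ lies in a compact, relatively open set $\cC'\subset\cS$ with the same trivial points as $\cC$. This set is invariant, because $S^1$ is connected. Let $\cU$ be the $\delta$-neighborhood of $\cC'$. For small $\delta$ we have $\ov\cU\subset\cO$ and $\ov\cU\cap\cS=\cC'$, and $K(\ov\cU)$ is relatively compact. For $t>0$, the equivariant map
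\[
F_t(\mu,\zeta):=\big(\zeta-K(\mu,\zeta),\ \|\zeta\|_\X-t\big)
\]
has no zeros on $\p\cU$ and none in $\R^2\times\X_0$.

Such maps have a rational degree of Fuller type, cf. \cite{DGJM91,IV03}. To define it, approximate $K$ by an equivariant map into a finite-dimensional invariant subspace, remove $\R^2\times\X_0$, and divide by $S^1$. Then $F_t$ becomes a section, with compact zero set, of an oriented orbibundle over an oriented orbifold whose dimension equals the rank. The degree is the Euler number of this section. It is additive and homotopy invariant, and a nondegenerate circle of zeros with isotropy group $\mathbb Z_m$ contributes $\pm1/m$.

The degree of $F_t$ on $\cU$ does not depend on $t$, and it is zero for large $t$. For small $t$, the zeros of $F_t$ lie near the trivial points $(\mu_0,0)$ of $\cC$. Near each of them we may replace $K$ by $L$, in view of \eqref{lin}. After a finite rank approximation, we deform $(I-L)|_{\X_m}$ on a small disc around $\mu_0$, keeping it invertible on the boundary, to the form ${\rm diag}(f_m(\mu),1,\dots,1)$. We can arrange that $f_m$ has exactly $|d_m(\mu_0)|$ zeros, all nondegenerate and with the sign of $d_m(\mu_0)$, and that no two of the $f_m$ have a common zero. Each zero of $f_m$ gives one circle of zeros with isotropy group $\mathbb Z_m$.

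The component $\X_0$ contributes the Leray--Schauder sign of $(I-L(\mu))|_{\X_0}$, which is constant on $\Pi$. Hence $\sum_mD_m/m=0$, where only finitely many terms are nonzero. The same argument in the subspace of $1/l$-periodic functions gives $\sum_{l\mid m}D_m/m=0$ for each $l\geq1$. Downward induction on $l$ shows that all $D_l$ vanish.
\end{proof}

It remains to assemble these results.

\begin{proof}[Proof of Theorem~\ref{MT}]
Set $\mu_j:=(2\pi/k_j^*,c_j^*)$ for $1\leq j\leq N_0$. By Lemma~\ref{L:lin}, $d_1$ vanishes at all other points of $\Sigma$. By Proposition~\ref{P:index},
\[
\sum_{j=1}^{N_0}d_1(\mu_j)=\pm1.
\]
If the components of $\cS$ through the points $(\mu_j,0)$ were all compact, this sum would be zero by Lemma~\ref{L:Hopf}. So one of these components, say $\cC$, is not compact. We let $(\lambda_*,c_*)$ be a point $\mu_j$ with $(\mu_j,0)\in\cC$. By Proposition~\ref{P:eq}, $\cC$ consists of solutions to \eqref{P}. Since $\cC$ is connected and $\Sigma$ is discrete, the nontrivial solutions are dense in $\cC$.

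To prove (i), suppose that nontrivial solutions $(\mu,\zeta)$ with $\eta=0$ accumulate at $(\lambda_*,c_*,0)$. By \eqref{lin} and the compactness of $L$, a subsequence of $\zeta/\|\zeta\|_\X$ converges to a nonzero element of the kernel of $I-L(\lambda_*,c_*)$ with $\eta=0$. This contradicts Lemma~\ref{L:lin}. As $\eta$ has mean zero, the nontrivial solutions near the bifurcation point have nonconstant profiles. They satisfy $u_1<c$ in $\ov{\Omega_\eta}$, because $c_*>1=\max U$.

If (ii) failed, the nontrivial solutions in $\cC$ would all belong to $\cS_N$ for some $N$. They are dense in $\cC$, and $\cC$ is closed in $\cO$. By Lemma~\ref{L:comp}, $\cC$ would then be compact, which is not the case.
\end{proof}

\end{document}
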